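\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\cc}{{\bf C}}
\newcommand{\rr}{{\bf R}}
\newcommand{\ov}{\overline}
\newcommand{\pd}{\partial}
\newcommand{\del}{\delta}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}

\title[Biholomorphisms of domains with a circle symmetry]{Boundary regularity of biholomorphisms of domains in $\cc^2$ with a circle symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a biholomorphism between smoothly bounded domains in $\cc^2$ extends to a diffeomorphism of the closures whenever one of the domains carries a nontrivial holomorphic circle action. No assumption is made on the Levi form, the type of the boundary, or the Bergman projection. The result applies to all Hartogs domains, including the non-pseudoconvex ones whose Bergman projection is irregular.
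\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

This paper concerns the boundary regularity of biholomorphisms between domains that need not be pseudoconvex. A domain is called \emph{smoothly bounded} if it is bounded and has $C^\infty$ boundary. Fefferman~\cite{Fe74} showed that biholomorphisms between such domains extend smoothly when the domains are strictly pseudoconvex. It is a long-standing problem whether the same holds for all smoothly bounded domains in $\cc^n$. In general complex surfaces it does not, by an example of Barrett~\cite{Ba86a}.

Two methods have been successful. The reflection principle settles the case of real analytic boundaries, by work of Diederich-Pinchuk~\cite{DP95} for $n=2$ and recently of Edigarian~\cite{Ed26} for all $n$. The method of Bell-Ligocka~\cite{BL80} applies when both domains satisfy Condition~R, that is, when their Bergman projections preserve smoothness up to the boundary. For pseudoconvex domains one of the two suffices, by Bell~\cite{Be81}. Condition~R holds on domains with transverse symmetries (Barrett~\cite{Ba82}). In $\cc^2$ it also holds on complete Hartogs domains and on nowhere wormlike pseudoconvex Hartogs domains (Boas-Straube~\cite{BS89,BS92}).

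For general Hartogs domains in $\cc^2$ this method breaks down. Indeed, the classical counterexamples to Condition~R belong to this class. They are the non-pseudoconvex domains of Barrett~\cite{Ba84} and Barrett-Forn{\ae}ss~\cite{BF86}, and the worm domains of Diederich-Forn{\ae}ss~\cite{DF77}; for the latter see Barrett~\cite{Ba92} and Christ~\cite{Ch96}. The automorphisms of the worm were determined by S.-C.~Chen (see the survey~\cite{BS99}), but we know of no earlier extension theorem covering the whole class. We will prove the following:

\begin{thm}\label{main}
Let $D,D'$ be smoothly bounded domains in $\cc^2$. Suppose that the circle acts continuously and nontrivially on $D$ by biholomorphisms. Then every biholomorphism $f\colon D\to D'$ extends to a $C^\infty$ diffeomorphism from $\ov D$ onto $\ov{D'}$.
\end{thm}

The action is not assumed to be linear or to extend to the boundary. The hypothesis holds, for instance, if $Aut(D)$ is compact and infinite. For linear actions we obtain:

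\begin{cor}
Let $D\subset\cc^2$ be a smoothly bounded Hartogs or circular domain. Then the automorphisms of $D$ are smooth on $\ov D$, and every smoothly bounded domain in $\cc^2$ biholomorphic to $D$ has boundary smoothly CR equivalent to $\pd D$.
\end{cor}

We do not settle the problem for domains without symmetry, or in higher dimensions.

The main difficulty is visible on the following piece of the model worm studied by Kiselman~\cite{Ki91} and Barrett~\cite{Ba92}:
$$
\{(z,w)\colon |z|<1,\ \bigl|\log|w|\bigr|<\pi/2,\ \RE (ze^{-i\log|w|})>0\}.
$$
This Hartogs domain has piecewise smooth boundary, and its automorphism
\begin{equation}\label{swap}
(z,w)\mapsto(z,z^{-i}/w)
\end{equation}
has no limit as $z\to0$. The map exchanges the faces on which $|w|$ is constant with the faces on which the normal rotates. We will see by scaling that such an exchange is the only possible obstruction, and then that a smooth boundary excludes it.

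Here is the plan. Section~\ref{sec2} contains two results valid in all dimensions: a comparison of boundary distances, and the smoothness of circle actions up to the boundary. In section~\ref{sec3} we localize the problem to certain circles, annuli, discs and points in the boundary. Section~\ref{sec4} gives a regularity estimate near those parts of these sets where the normal direction is almost constant. The rotation of the normal is treated in section~\ref{sec5}, where we prove Theorem~\ref{main}.

\section{Two results in arbitrary dimension}\label{sec2}

Throughout, $f\colon D\to D'$ is a biholomorphism between smoothly bounded domains and $g=f^{-1}$. We write $\del,\del'$ for the distances to the boundaries, and $\rho,\rho'$ for defining functions. The letters $c,C$ denote positive constants that may change from line to line.

The disc construction in the first lemma is due to Edigarian~\cite[Lemmas 2.1 and 3.1]{Ed26}, who obtained a weaker estimate for proper maps of $C^1$ domains. We get a power by iterating on the radius of convergence instead of the boundary distance.

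\begin{lemma}\label{dist}
There is $\eta>0$ such that $c\del(z)^{1/\eta}\leq\del'(f(z))\leq C\del(z)^\eta$ on $D$.
\end{lemma}

\begin{proof}
Fix small $h,r_0>0$. Let $R(z)$ be the largest $r\leq r_0$ such that the germ of $f$ at $z$ extends holomorphically to the ball $B(z,r)$ with modulus at most $\sup_D|f|$. Let $d=\del'(f(z))$ be small, and let $\nu,\nu'$ be the inner unit normals at the boundary points nearest to $z$ and $f(z)$.

The disc $A(\zeta)=g(f(z)+hd\zeta\nu')$, $|\zeta|\leq1$, lies in $B(z,Ch)$ by the Schwarz lemma. On the arc $\Gamma=\{e^{i\theta}\colon|\theta|\leq\pi/3\}$ we have $\del'(f\circ A)\geq(1+h/3)d$. Put
$$
m=\inf_\Gamma R\circ A,\qquad v(\zeta)=\frac{m\zeta}{6\zeta-8}\,\nu .
$$
The factor $\zeta/(6\zeta-8)$ has modulus at most $1/2$ on the unit circle, and real part at least $1/26$ off $\Gamma$. Hence, for $h,r_0$ small, $|\zeta|=1$, $\zeta\notin\Gamma$ and $0\leq t\leq1$, the point $A(\zeta)+tv(\zeta)$ lies in $D$, at distance at least $\del(A(\zeta))+tm/52$ from $\pd D$.

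Let $f_\zeta$ be the extension of $f$ to $B(A(\zeta),m)$ if $\zeta\in\Gamma$, and $f_\zeta=f$ otherwise. The mean of $f_\zeta(A(\zeta)+tv(\zeta)+a)$ over the unit circle is holomorphic in $(t,a)$ near $[0,1]\times\{0\}$. It equals $f(z+a)$ for small $t,a$, and hence also for $t=1$ and small $a$. For $t=1$ it is holomorphic in $|a|<m/52$ and bounded by $\sup|f|$. Thus $R(z)\geq m/52$.

We have found $z_1$ with $\del'(f(z_1))\geq(1+h/3)d$ and $R(z)\geq cR(z_1)$. After $O(\log(1/d))$ such steps we reach a fixed compact set, so $R(z)\geq cd^N$ for some $N$.

If $\del(z)<R(z)/2$, the extension of $f$ sends the boundary point nearest to $z$ into $\pd D'$, and Cauchy's inequality gives $d\leq C\del(z)/R(z)$. This inequality is trivial in the other case. Therefore $d^{N+1}\leq C\del(z)$. The other estimate follows by symmetry.
\end{proof}

\begin{prop}\label{action}
A continuous circle action $\varphi_t$ by biholomorphisms on a smoothly bounded domain $D\subset\cc^n$ extends to a smooth action on $\ov D$.
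\end{prop}

\begin{proof}
By H.~Cartan's theorem, $\varphi_t$ is the flow of a holomorphic vector field $X=\sum X_j\pd/\pd z_j$. It suffices to show that $X$ is smooth on $\ov D$.

\medskip\noindent{\bf Step 1.} \emph{$X$ and $\dv X$ are in $L^2(D)$.}
The operators $U_th=\det\varphi_t'\cdot h\circ\varphi_t$ form a unitary representation of the circle on the Bergman space. Decompose a polynomial $h$ as $\sum h_m$, with $U_th_m=e^{imt}h_m$. On a compact set the last identity persists for small complex $t$, so there $|h_m|\leq Ce^{-c|m|}\|h_m\|$. Also $|h_m|\leq C\del^{-n}\|h_m\|$ on $D$. The three circles theorem on internally tangent balls gives
$$
|h_m|\leq C\del^{-n}e^{-c|m|\del}\|h_m\|\quad\text{on } D.
$$
By Bell's lemma~\cite{Be81}, for each $N$ there is $\tilde h=O(\del^N)$ such that $h-\tilde h$ is orthogonal to the Bergman space. Hence $\|h_m\|^2=\langle\tilde h,h_m\rangle\leq C|m|^{n-N}\|h_m\|$. It follows that $\dv(hX)=\sum imh_m\in L^2$. Now take $h=1$ and $h=z_j$.

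\medskip\noindent{\bf Step 2.} \emph{For each $k\geq1$ and $|\alpha|=k$, the field $Y=\pd^\alpha X$ satisfies}
\begin{equation}\label{tang}
|Y\rho|\leq C\Bigl(1+\sum_{l<k}|\nabla^lX|+\del|\nabla^kX|\Bigr).
\end{equation}
Let $\psi\in C^\infty(\ov D)$ be real. The $t$-derivative of $\psi\circ\varphi_t\,|\det\varphi_t'|^2$ equals $2\RE\dv(\psi X)\circ\varphi_t\,|\det\varphi_t'|^2$. Integration over $D\times[0,2\pi]$ gives $\int_D\RE\dv(\psi X)=0$.

Take linear coordinates in which the real $z_1$-direction $e_1$ points into $D$ at a given boundary point. Near that point $X^\sigma=X(\cdot+\sigma e_1)$ and its divergence converge in $L^2$ as $\sigma\downarrow0$. By the divergence theorem, $\RE X^\sigma\rho\to0$ in the sense of distributions on $\pd D$.

As in the smooth reflection principle~\cite{NWY80}, choose smooth functions $a_j$ equal to $\rho_{z_j}$ on $\pd D$, with $\pd a_j/\pd\ov z_1$ vanishing to infinite order there. Put $u=\sum a_jX_j$. Then $u$ has polynomial growth and $\pd u/\pd\ov z_1$ is smooth up to the boundary. On each slice parallel to the $z_1$-axis, $u$ has a distributional boundary value, which depends continuously on the slice. By the above, its real part vanishes.

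Boundary regularity for the planar Dirichlet problem, followed by the Cauchy-Riemann equations, shows that $\pd_1^ku$ is bounded, uniformly in the slice. Since $a_j-\rho_{z_j}=O(\del)$, Leibniz' rule gives \eqref{tang} for $Y=\pd_1^kX$. The $k$th powers of the derivatives in an open set of directions span all $\pd^\alpha$ with $|\alpha|=k$. This proves \eqref{tang}.

\medskip\noindent{\bf Step 3.} \emph{$|\nabla^kX|\leq C_k\del^{-3}$ for all $k$.} This will finish the proof, by integration along normals.

Assume that $D$ lies in the unit ball, and replace $\del$ by $-\rho<1$. For $\sigma>0$ put
$$
W=\del^{3-|z|^2}\Bigl(\frac{\del}{\del+\sigma}\Bigr)^{n+k},\qquad M=\max_{|\alpha|=k}\ \max_D W|\pd^\alpha X|.
$$
The maximum is attained, say at $z_0$ by $Y=\pd^\alpha X$. We must show that $M$ stays bounded as $\sigma\to0$. Otherwise $M\to\infty$ and $z_0\to\pd D$ along a sequence.

If $\tilde z$ lies on the inner normal issuing from $z$, then $1/W(\tilde z)\leq C(\del(z)/\del(\tilde z))^2/W(z)$. Integrating, we get $|\nabla^lX|\leq CM\del/W$ for $l<k$. By \eqref{tang},
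$$
|Y|\leq M/W,\qquad |Y\rho|\leq CM\del/W .
$$
Let $\ell=\log(1/\del)$ and $\ell_0=\ell(z_0)$. On the shell $|\ell-\ell_0|\leq1$,
$$
\log\frac{W(z)}{W(z_0)}=2\ell_0\RE\langle z-z_0,z_0\rangle+\ell_0|z-z_0|^2+O(1).
$$
So the holomorphic field $Z=W(z_0)M^{-1}e^{2\ell_0\langle z-z_0,z_0\rangle}Y$ satisfies on the shell
$$
|Z(z_0)|=1,\qquad |Z|\leq Ce^{-\ell_0|z-z_0|^2},\qquad |Z\ell|\leq C.
$$
Its complex integral curve $\gamma$ through $z_0$ therefore exists and stays in the shell for $|\zeta|\leq c$, where $c$ is independent of $\sigma$. Taking means over $|\zeta|=c$, we obtain
$$
0=\log|\gamma'(0)|\leq\operatorname{mean}\log|\gamma'|\leq\log C-\ell_0\operatorname{mean}|\gamma-z_0|^2\leq\log C-c^2\ell_0 .
$$
This is impossible, as $\ell_0\to\infty$.
\end{proof}

\section{Contact sets}\label{sec3}

From now on we are in the setting of Theorem~\ref{main}. We divide the action by its finite kernel and transport it to $D'$ by $f$. By Proposition~\ref{action} both actions are smooth on the closures. The roles of $D$ and $D'$ are now symmetric, and objects attached to $D'$ will carry a prime. For a compact set $A\subset\pd D$, let $C_f(A)$ be the cluster set of $f$ at $A$.

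A function $F$ has \emph{weight} $m$ if $F\circ\varphi_t=e^{imt}F$. The Fourier series of the coordinate functions converge in $C^1(\ov D)$. Hence $\ov D$ is embedded by finitely many holomorphic functions $F_j\in C^\infty(\ov D)$ of weights $m_j$. In particular, $f$ is smooth wherever all $F_j'\circ f$ are.

\subsection{Coordinates}
The function $X\rho$ is purely imaginary on $\pd D$. We call $p\in\pd D$ \emph{transversal} if $X\rho(p)\neq0$, and \emph{tangential} otherwise. The real flow of $-iX$ multiplies $F_j$ by $e^{m_jt}$.

Let $p$ be tangential and not fixed by the action. Take the maximal integral curve of $-iX$ through $p$ that stays in $\pd D$; it may reduce to $p$. The closure of the union of its rotations is called a \emph{contact set}. Since the $F_j$ are bounded, the curve is infinite in at most one direction, and in that direction it converges to a fixed point. A fixed point of $\pd D$ that does not arise in this way is a contact set by itself.

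\begin{lemma}\label{chart}
An invariant neighborhood in $\ov D$ of a contact set $K$ is embedded in $\cc^2$ by two functions $z,w$ of weights $0$ and $\pm1$. Each is a quotient of holomorphic functions in $C^\infty(\ov D)$ that have a weight, with denominator not vanishing near $K$. With $s=\pm\log|w|$, we have $K=\{z=0,\ s\in I\}$ for a compact interval $I\subset[-\infty,\infty]$.
\end{lemma}

\begin{proof}
If $\varphi_t$ has finite order, fixes $p\in K$, and has differential equal to the identity there, then averaging shows that $\varphi_t$ is the identity near $p$, and hence everywhere.

Suppose that $K$ has no fixed point. The stabilizer of $p\in K$ fixes the covector $\pd\rho(p)$ and the nonzero vector $X(p)$ in its kernel. So the stabilizer is trivial. Consequently some Laurent monomial $w$ in those $F_j$ that do not vanish at $p$ has weight $1$. One of the invariant functions $F_jw^{-m_j}$ is independent of $w$ at $p$. Subtracting a constant from it, we obtain $z$.

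If $p\in K$ is fixed, the weights of the action on the tangent space are $0$ and $\pm1$. We then choose $z$ and $w$ among the $F_j-F_j(p)$.

In both cases $\mathcal L_X(dz\wedge dw)=\pm i\,dz\wedge dw$. So the Jacobian of $(z,w)$ satisfies a linear differential equation along the integral curve, and it has no zero on $K$. Since $w$ is injective on $K$, the lemma follows.
\end{proof}

In these coordinates $D$ is given by $\rho(z,s)<0$, where $\rho$ is a smooth rotation invariant function of $(z,w)$ and $\rho_z\neq0$. The interval $I$ is a component of the zero set of $\rho(0,\cdot)$. In particular, the contact sets partition the set of tangential points. Let $\theta(s)$ be a continuous argument of $-\rho_{\ov z}(0,s)$, so that $e^{i\theta(s)}$ is the inner normal direction in the $z$-plane.

A \emph{box} around $K$ is a set $V=\{|z|<r_0,\ s\in J\}$, where $J$ is an interval neighborhood of $I$. We take $r_0$ small, and then $J$ so close to $I$ that each slice
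$$
\Omega_s=\{|z|<r_0\colon\rho(z,s)<0\}
$$
is $C^1$-close, after dilation, to the half-disc with direction $\theta(s)$. We also require $\theta$ to be almost constant on each component of $J\setminus I$. Boxes will be shrunk without comment.

A holomorphic function $G$ of weight $m$ on $V\cap D$ equals $a_s(z)w^{\pm m}$ on $\Omega_s$, with $a_s$ holomorphic. We claim that
\begin{equation}\label{agree}
a_{s_1}=a_{s_2}\ \text{ on }\Omega_{s_1}\cap\Omega_{s_2},\qquad\text{if }|\theta(s_1)-\theta(s_2)|\leq3\pi/4 .
\end{equation}
Indeed, the germs of $a_s$ at $\frac{r_0}2e^{i\theta(s)}$ are analytic continuations of one another. Continuation along a path in an interval depends only on the endpoints. So these germs define a single family of germs along the arc $\frac{r_0}2e^{iu}$, $u\in\theta(J)$, which agrees with $a_s$ for $|u-\theta(s)|\leq3\pi/8$. Finally, $\Omega_{s_1}\cap\Omega_{s_2}$ is connected and contains the point of the arc with $2u=\theta(s_1)+\theta(s_2)$.

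We call $K$ \emph{exterior} if $\rho(0,s)\geq0$ for all $s$ near $I$.

\begin{lemma}\label{easy}
The map $f$ is smooth near each transversal point, and near each contact set that is not exterior.
\end{lemma}

\begin{proof}
Let $G$ be holomorphic of weight $m$. At a transversal point $p$, one of the real fields $\pm iX$ points into $D$. Its flow for a small time maps a neighborhood of $p$ in $\ov D$ smoothly into $D$, and multiplies $G$ by a constant. So $G$ is smooth near $p$.

If $K$ is not exterior, then $0\in\Omega_{s_1}$ for some $s_1\in J$. Let $a$ be the germ of $a_{s_1}$ at $0$. Applying \eqref{agree} at the adjacent end of $I$, then along $I$, and then just beyond its ends, we find that
\begin{equation}\label{across}
G=a(z)w^{\pm m}\quad\text{near }K.
\end{equation}
If $K$ has a fixed point and the exponent is negative, then $a=0$. So $G$ is smooth near $K$.
\end{proof}

By \eqref{across}, if $K$ is not exterior in one system of coordinates, then the function $z$ of any other system vanishes at points of $D$ arbitrarily near $K$. Thus being exterior does not depend on the coordinates.

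\subsection{Exterior contact sets}
Let $K$ be exterior. We choose $J$ so that $\rho(0,\cdot)\geq0$ on $J$ and $\rho(0,\cdot)>0$ at its finite ends. For small $r$, the set $U_r=V\cap D\cap\{|z|<r\}$ then has its relative boundary in $D$ contained in $\{|z|=r\}$.

On $V\cap D$ we have $z\neq0$, and there is a holomorphic branch $\zeta=\log z=\xi+iu$ with
\begin{equation}\label{angle}
|u-\theta(s)|\leq\pi/2+O(|z|).
\end{equation}
Let $B=\zeta(V\cap D)$. Every holomorphic function of weight $m$ on $V\cap D$ has the form
\begin{equation}\label{base}
G=a(\zeta)w^{\pm m},\qquad a\text{ holomorphic on }B .
\end{equation}
To see this, consider two points with the same $\zeta$, lying on slices $s_1,s_2$. If \eqref{agree} does not apply directly, choose $s_3\in I$ with $2\theta(s_3)=\theta(s_1)+\theta(s_2)$. By \eqref{angle} we have $z\in\Omega_{s_3}$, and we apply \eqref{agree} twice.

Let $\theta_-$ and $\theta_+$ be the minimum and maximum of $\theta$ on $I$. We say that $K$ is \emph{twisted} if $\theta_-<\theta_+$. Put
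$$
u_\pm=\theta_\pm\pm\pi/2,\qquad \Sigma=\{u_-<u<u_+\}.
$$
A \emph{substrip} is a set $\{u_-+\gamma\leq u\leq u_+-\gamma\}$ with $\gamma>0$. Every point of a substrip with $\xi$ sufficiently negative is the $\zeta$-coordinate of a point of $D$ with $s\in I$. A limit \emph{in substrips} means a uniform limit as $\xi\to-\infty$ in each substrip.

\begin{prop}\label{match}
For each exterior contact set $K$ there is an exterior contact set $K'\subset\pd D'$ with $C_f(K)=K'$ and $C_g(K')=K$.
\end{prop}

\begin{proof}
Let $x_j\to K$ and $f(x_j)\to q$. Suppose that $q$ is transversal. The flow of one of the fields $\pm iX'$ then carries the points $f(x_j)$ into a fixed compact subset of $D'$. The corresponding paths in $D$ keep $z=z(x_j)$ constant, so they stay in $U_r$. Their endpoints tend to $\pd D$, since $z(x_j)\to0$. This is a contradiction.

So $q$ lies in a contact set $K'$. Suppose that $K'$ is not exterior. Then $g$ is smooth near $K'$ by Lemma~\ref{easy}, and it maps $K'$ into $K$. By \eqref{across}, $z\circ g=a(z')$ near $K'$, with $a(0)=0$. Thus $z\circ g$ vanishes at points of $D'$ close to $K'$, which is impossible. Hence $K'$ is exterior.

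We now show that $C_f(K)\subset K'$ by a length-area argument. If not, take a box $V'$ whose closure omits a point of $C_f(K)$, and fix a small $r$. Since $K$ is connected, there are curves in $D$ tending to $K$ whose images contain arcs $\gamma_j\subset U'_r$ on which $|z'|$ goes from $o(1)$ to $r$. Let $|z|\leq\e_j$ on $g(\gamma_j)$, where $\e_j\to0$.

Cover $J'$ by finitely many intervals on which $\theta'$ is almost constant. After passing to a subsequence, there is one of them, $J''$, such that the set $T_j$ of values of $|z'|$ on $\gamma_j\cap\{s'\in J''\}$ has measure at least $c$. For $\tau\in T_j$ choose measurably a point of $\gamma_j\cap\{s'\in J''\}$ whose first coordinate $a(\tau)$ has modulus $\tau$.

Issue from this point the segments $z'=a(\tau)+te^{i\alpha}$, $0\leq t\leq r_0'/2$, with $w'$ constant and $\alpha$ in a fixed short interval around $\theta'(J'')$. They lie in $V'\cap D'$ and end in a fixed compact set. For a fixed small $r_1$, their images under $g$ must therefore leave $U_{r_1}$. So $\log|z|$ varies along each of them by at least $L_j=\log(r_1/\e_j)$.

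Let $O_j$ be the set of first coordinates of those points of $V'\cap D'\cap\{s'\in J''\}$ which $g$ maps into $U_{r_1}\cap\{|z|>\e_j\}$. By \eqref{base} and Lemma~\ref{chart}, $z\circ g$ is a function of $z'$ on $O_j$. This function has bounded multiplicity, because $z'\circ f$ is likewise a meromorphic function of $\zeta$, and $\IM\zeta$ is bounded. Let $\omega=|d\log(z\circ g)/dz'|$ on $O_j$, and $\omega=0$ elsewhere. Then $\int\omega^2\,dA\leq CL_j$. Averaging over $\alpha$ and $\tau$, we get
$$
cL_j\leq\int\omega(z')\int_{T_j}\frac{d\tau}{|z'-a(\tau)|}\,dA(z')\leq C\|\omega\|_{L^2}\leq CL_j^{1/2}.
$$
Here the inner integral is bounded in $L^2$ on bounded sets, since $|a(\tau)-a(\tilde\tau)|\geq|\tau-\tilde\tau|$ and $\log|\tau-\tilde\tau|$ is integrable. As $L_j\to\infty$, we have a contradiction.

By symmetry, $C_g(K')$ lies in one contact set, which must be $K$. Thus $x\to K$ if and only if $f(x)\to K'$, and the proposition follows.
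\end{proof}

\section{A local regularity estimate}\label{sec4}

Fix $K,K'$ as in Proposition~\ref{match}, and boxes $V,V'$ such that $f(V\cap D)$ is relatively compact in $V'$. We read $f$ in the coordinates of these boxes. Let $S$ be the closed set of boundary points near which $f$ is not $C^\infty$. By a \emph{cutoff} we mean a smooth function $\chi$, with $0\leq\chi\leq1$, compactly supported in $V$. Its \emph{shell} is $T(\chi)=\supp\chi\cap\supp(1-\chi)$.

The next proof uses Bell's integration by parts~\cite{Be81} and, as in Barrett~\cite{Ba86b}, a holomorphic vector field that is almost normal to the boundary. Its last step is related to the division arguments of~\cite{BC82,DF82}. In place of any global regularity, we use high powers of a holomorphic weight to suppress the errors on the shell.

\begin{prop}\label{local}
For each $k$ there is $\e>0$ with the following property. Let $\chi$ be a cutoff and let $E$ be holomorphic near $\ov{V'}$. Assume that
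\begin{itemize}
\item[(a)] on $\pd D\cap\supp\chi$, the direction of $-\rho_{\ov z}$ makes an angle at most $\e$ with a fixed direction;
\item[(b)] the cluster values of $|E\circ f|$ are less than $2^{1+\e}$ on $S\cap\supp\chi$, and less than $1/2$ on $S\cap T(\chi)$.
\end{itemize}
Let $p\in\pd D$, with $\chi=1$ near $p$. Then
$$
|\pd_z^jf(x)|\leq C\del(x)^{-1},\qquad j\leq k,
$$
for all $x\in D$ near $p$ with $|E(f(x))|\geq2$.
\end{prop}

\begin{proof}
Choose an integer $\ell\geq k(3+2/\eta)$ and put $N=k\ell$. The number $\e\leq1/(2N)$ will depend only on $N$. We may assume that $p\in S$ and that the fixed direction is the positive real axis.

Multiply $\chi$ by a cutoff that equals $1$ near $S\cap\supp\chi$ and has support close to that set. This adds no point of $S$ to the shell. We may thus assume that $|E\circ f|\leq2^{1+\e}$ near $\supp\chi$, and that (a) holds there with $2\e$ in place of $\e$. The shell is a finite union of compact pieces of two kinds. Near a \emph{regular} piece $f$ is smooth, and near a \emph{small} piece $|E\circ f|\leq1/2$.

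Let $\Delta=\det f'\in L^2$, and let $q$ be a power, of exponent at most $\ell$, of one of the coordinates in $V'$. For a large integer $m$ put
$$
h=qE^m,\qquad H=\Delta\cdot h\circ f,\qquad \Theta=2^{(1+2\e)m},\qquad t=2^{-m/N},\qquad \Lambda=-\pd_z .
$$
Constants below do not depend on $m$.

\medskip\noindent{\bf Step 1.} \emph{Regularization.} Let
$$
G(z,w)=\int_0^\infty H(z+\tau,w)\,\frac{\tau^{2N-1}e^{-\tau/t}}{(2N-1)!\,t^{2N}}\,\omega(\tau)\,d\tau,
$$
where $\omega$ is smooth, equals $1$ near $0$, and has small support. Then $G$ is holomorphic in the part of $D$ near $\supp\chi$, and
\begin{equation}\label{res}
(1+t\Lambda)^{2N}G=H+H_0 .
\end{equation}
Here $H_0$ and each of its derivatives are $O(e^{-c/t}\Theta)$. For $j\leq2N$ we have the following $L^2$ bounds:
\begin{equation}\label{bounds}
\|\Lambda^jG\|\leq
\begin{cases}
Ct^{-j}\Theta&\text{near }\supp\chi,\\
C\Theta&\text{near regular pieces},\\
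Ct^{-j}&\text{near small pieces}.
\end{cases}
\end{equation}
Note that $t^{-2N}\leq\Theta^2$. Therefore
\begin{equation}\label{shell}
t^j\int_{T(\chi)\cap D}|\Lambda^aG|\,|\Lambda^bG|\leq C\Theta^2,\qquad a,b\leq2N,\quad a+b\leq2N+j .
\end{equation}

\medskip\noindent{\bf Step 2.} \emph{With $F=\Lambda^{2N}G$, we have $|\langle\chi H,F\rangle|\leq C\Theta^2$.}
Take $M\geq2N/\eta$. Since $\rho'_{z'}\neq0$, repeated use of Leibniz' rule gives
$$
h=(\rho')^Mh_1+\pd_{z'}(\rho'h_2),
$$
where $h_1,h_2$ are obtained from $h$ by fixed differential operators of order at most $M$. Put $\tilde F=\det g'\cdot(\chi F)\circ g$. A change of variables and an integration by parts give
$$
\langle\chi H,F\rangle=\int_{D'}h\ov{\tilde F}=\int_{D'}(\rho')^Mh_1\ov{\tilde F}-\int_{D'}\rho'h_2\,\ov{\pd_{\ov z'}\tilde F}.
$$
In $\pd_{\ov z'}\tilde F$ only $\chi\circ g$ is differentiated, and $|\rho'\nabla g|\leq C$. Changing variables back and using Lemma~\ref{dist}, we obtain
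$$
|\langle\chi H,F\rangle|\leq C\Theta\int_{\supp\chi\cap D}\del^{2N}|\Delta||F|+C\int_{T(\chi)\cap D}|h_2\circ f||\Delta||F| .
$$
By Cauchy's inequalities, $\|\del^{2N}F\|\leq C\Theta$ on $\supp\chi$. On regular pieces, $|h_2\circ f|$ and $\|F\|$ are at most $C\Theta$. On small pieces, $|h_2\circ f|\leq C$ and $\|F\|\leq Ct^{-2N}$. The assertion follows.

\medskip\noindent{\bf Step 3.} \emph{The numbers $n_j=(\int_D\chi|\Lambda^jG|^2)^{1/2}$ satisfy $n_j\leq C\Theta$ for $j\leq N$.}
We integrate by parts as if $G$ were smooth up to the boundary. This is justified by applying the argument to $G(z+\sigma,w)$ and letting $\sigma\downarrow0$ in the resulting inequalities.

Let the indices $1,2$ denote derivatives in $\RE z,\IM z$. The real field $Y=\pd_2-(\rho_2/\rho_1)\pd_1$ is tangent to $\pd D$. On holomorphic functions, $\Lambda=i\beta Y$ with $\beta=(1+i\rho_2/\rho_1)^{-1}=1+O(\e)$. Thus, for holomorphic $\Phi,\Psi$ and a smooth function $b$ supported in $\supp\chi$,
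\begin{align}
\langle b\Phi,\Lambda\Psi\rangle&=\langle b(\ov\beta/\beta)\Lambda\Phi,\Psi\rangle+\langle b_1\Phi,\Psi\rangle,\label{ibp1}\\
\langle b\Phi,\Lambda\Phi\rangle&=-\int_{\pd D}b|\Phi|^2\frac{\rho_{\ov z}}{|\nabla\rho|}\,dS+\int_Db_{\ov z}|\Phi|^2,\label{ibp2}
\end{align}
where $b_1$ is a combination of $b$ and $Yb$ with smooth coefficients.

Apply \eqref{ibp1} repeatedly to $t^j\langle\chi\Lambda^jG,\Lambda^{2N}G\rangle$, $0\leq j\leq2N$, until the two orders differ by at most one. Terms in which $\chi$ is differentiated are bounded by \eqref{shell}. The remaining lower order terms are balanced in the same way. They are then bounded by sums of terms $Ct^jn_an_b$ with $|a-b|\leq1$ and $a+b<2N+j$.

In the leading term, $\chi$ is multiplied by a factor $1+O(N\e)$. Let $\e$ be small. If $j=2i$, the real part of the leading term is at least $\frac12t^{2i}n_{N+i}^2$. If $j=2i+1$, the boundary integral in \eqref{ibp2} contributes a nonnegative real part, by (a). So in this case the real part is at least $-Ct^{2i+1}n_{N+i}^2-C\Theta^2$.

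Put $Q=\sum_{i=0}^Nt^{2i}n_{N+i}^2$ and $Q_0=\sum_{j<N}n_j^2$. Summing over $j$ with the binomial coefficients, we get
\begin{equation}\label{garding}
\RE\langle\chi(1+t\Lambda)^{2N}G,F\rangle\geq\tfrac12Q-CtQ-Cn_NQ_0^{1/2}-CQ_0-C\Theta^2 .
\end{equation}
By \eqref{ibp1} and \eqref{shell}, we also have $n_j^2\leq Cn_{j-1}(n_j+n_{j+1})+C\Theta^2$ for $1\leq j<N$, while $n_0\leq C\Theta$. Hence $Q_0\leq\gamma n_N^2+C_\gamma\Theta^2$ for every $\gamma>0$. The left side of \eqref{garding} is at most $C\Theta^2$, by \eqref{res}, \eqref{bounds} and Step~2. For large $m$ we conclude that $Q+Q_0\leq C\Theta^2$.

\medskip\noindent{\bf Step 4.} \emph{Division.} Let $x$ be near $p$, with $|E(f(x))|\geq2$, and write $\del=\del(x)$. Choose the least $m$ for which $t\leq\del$. Then $2^m\leq2\del^{-N}$, so $2^{-m}\Theta\leq C\del^{-1}$. By Step~3 and Cauchy's inequalities,
$$
|\Lambda^{i+j}G(x)|\leq C\del^{-2-i}\Theta,\qquad j\leq N,\quad i\leq2N.
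$$
Set $\Phi=\Delta\cdot(E\circ f/2)^m$. From \eqref{res}, we get for each of our monomials $q$
\begin{equation}\label{point}
|\pd_z^j(\Phi\cdot q\circ f)(x)|\leq C\del^{-3},\qquad j\leq N .
\end{equation}
On the other hand, $|\det g'|\leq C(\del')^{-2}$, so Lemma~\ref{dist} gives $|\Phi(x)|\geq|\Delta(x)|\geq c\del^{2/\eta}$.

Let $f_0$ be a component of $f$, and put $\sigma=(3+2/\eta)/\ell\leq1/k$. We prove by induction on $j\leq k$ that $|\pd_z^jf_0(x)|\leq C\del^{-j\sigma}$. The case $j=0$ is clear. For $j\geq1$, let $P$ be the Taylor polynomial of $f_0$ in $z$ at $x$, of degree $j-1$. Its coefficients are $O(\del^{-(j-1)\sigma})$. Expanding $(f_0-P)^\ell$ and using \eqref{point}, we find
$$
\frac{(j\ell)!}{(j!)^\ell}\,|\Phi(x)|\,|\pd_z^jf_0(x)|^\ell=\bigl|\pd_z^{j\ell}\bigl(\Phi(f_0-P)^\ell\bigr)(x)\bigr|\leq C\del^{-3-\ell(j-1)\sigma}.
$$
This completes the induction and the proof.
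\end{proof}

The weights will be built from the following polynomial.

\begin{lemma}\label{peak}
There is a polynomial $P(z')$, with $P(0)=0$, having the following property. Every neighborhood of $K$ contains the support of a cutoff $\chi_0$, equal to $1$ near $K$, such that the cluster values of $\RE P\circ f$ are nonpositive on $S\cap\supp\chi_0$ and negative on $S\cap T(\chi_0)$.
\end{lemma}

\begin{proof}
Consider the two rays $\arg z'=u'_\pm$. Take $P=\alpha z'$ if they are not opposite, and $P=\alpha z'^2$ if they are. For a suitable constant $\alpha$, we have $\RE P<0$ in small angles around both rays.

Let $q$ be a cluster value of $f$ at a point $p\in S$ close to $K$. Then $q$ is close to $K'$. Suppose that $z'(q)\neq0$ and that $z'(q)$ is outside the two angles. By \eqref{angle}, $\zeta'(q)$ lies in a fixed substrip of $\Sigma'$, and hence in $B'$. By \eqref{base}, $g$ extends holomorphically across $q$. Its Jacobian does not vanish there, because it does not vanish at the points of $D'$ with the same $\zeta'$. Thus $f$ is smooth near $g(q)=p$, a contradiction. We conclude that either $z'(q)=0$ or $\RE P(z'(q))<0$.

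Take a small box $V''$ around $K'$, and let $A'=\pd D'\cap V''\cap\{z'=0\}$. This is a compact union of exterior contact sets. By Proposition~\ref{match}, the compact set $A=C_g(A')$ contains $K$ and satisfies $C_f(A)=A'$. It lies in a prescribed neighborhood of $K$ if $V''$ is small. Let $\chi_0=1$ near $A$, with support so close to $A$ that the cluster values of $f$ on it lie in $V''$. Then $z'\neq0$ at all cluster values of $f$ on $\pd D\cap T(\chi_0)$.
\end{proof}

\begin{cor}\label{extreme}
Suppose that for each compact interval $L\subset(\theta_-,\theta_+)$ there is a neighborhood of $K$ in which $S$ has no point with $\theta(s)\in L$. Then, for every $k$, the map $f$ is $C^k$ near $K$. In particular, this conclusion holds if $K$ is not twisted.
\end{cor}

\begin{proof}
It suffices to consider $p\in K$ with $\theta=\theta_\pm$, say $\theta=\theta_+$. Fix $k$, and let $\e$ be given by Proposition~\ref{local}. If $K$ is not twisted, put $\chi_1=1$. Otherwise let $\chi_1$ be a smooth function of $\theta(s)$, equal to $1$ for $\theta\geq\theta_+-\gamma$ and to $0$ for $\theta\leq\theta_+-2\gamma$, where $\gamma>0$ is small.

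Let $\chi=\chi_0\chi_1$, with $\chi_0$ from Lemma~\ref{peak} supported very close to $K$. Then (a) holds, and $S\cap T(\chi)\subset T(\chi_0)$. So (b) holds for $E=2^{1+\e/2}e^{C_0P}$ when $C_0$ is large. Since $P(0)=0$ and $C_f(K)=K'$, we have $|E\circ f|\geq2$ near $p$. Hence $\pd_z^jf=O(\del^{-1})$ near $p$, for $j\leq k$.

By \eqref{base}, the components of $f$ have the form $a(\zeta)w^m$ with $|m|\leq1$. All their derivatives of order at most $k$ are therefore $O(\del^{-2})$; near $w=0$ we use Cauchy's inequality in $w$. So $f$ is $C^{k-3}$ near $p$, and $k$ is arbitrary.
\end{proof}

\section{Twisted contact sets}\label{sec5}

We now assume that $K$ is twisted, so that $I$ has positive length. Our aim is to verify the hypothesis of Corollary~\ref{extreme}.

If $K$ contains a fixed point, then it is approached by fixed points in $D$. Their images are fixed points with the same tangent weights, and they approach $K'$. The same holds with $K$ and $K'$ exchanged. After reversing the action if necessary, we may thus assume that $w$ and $w'$ have weight $1$, and that $s_*=\max I$ and $s_*'=\max I'$ are less than $+\infty$. By \eqref{base}, near $K$ the map $f$ is given by
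\begin{equation}\label{form}
\zeta'=\la(\zeta),\qquad w'=h(\zeta)w,\qquad s'=s+b(\zeta),\qquad b=\log|h| .
\end{equation}
Let $\mu$ be the function that plays the role of $\la$ for $g$. Then $\mu\circ\la$ is the identity at the $\zeta$-coordinates of all points close to $K$, and similarly for $\la\circ\mu$.

\begin{lemma}\label{conf}
Let $u'=\nu u+c_0$ be the increasing affine map from $(u_-,u_+)$ onto $(u'_-,u'_+)$. Then, in substrips, $\RE\la\to-\infty$, $d\la/d\zeta\to\nu$, and $\IM\la-u'\to0$.
\end{lemma}

\begin{proof}
By Proposition~\ref{match} and \eqref{angle}, $\RE\la\to-\infty$ in substrips, and the limit values of $\IM\la$ lie in $[u'_-,u'_+]$. We first show that $u'_\pm$ are not limit values.

Suppose that $\IM\la(\zeta_j)\to u'_+$, say, where $\zeta_j=\xi_j+iu_j$ lies in a substrip and $\xi_j\to-\infty$. Fix a small $\gamma>0$. By Harnack's inequality, $\la-\la(\zeta_j)\to0$ uniformly on the rectangles
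$$
\xi_j\leq\xi\leq\xi_j+1,\qquad u_-+\gamma\leq u\leq u_+-\gamma .
$$
Take an inner normal segment to $K'$ on which $\arg z'$ equals the midpoint of $(u'_-,u'_+)$. Its image under $g$ is a curve tending to $K$. For each $\xi\in[\xi_j,\xi_j+1]$, this curve has a point with $\RE\zeta=\xi$. Such a point lies outside the rectangle, so its coordinate $u$ is within $\gamma$ of $u_+$ or $u_-$, and $|u-\theta(s)|$ is close to $\pi/2$. Rotating $z$ towards the direction $\theta(s)$ then decreases $\rho$.

We thus obtain, for each such $\xi$, a vertical segment of length at most $2\gamma$ that joins this point to the rectangle. The function $\la$ is injective on the union of these segments. The image of each has length at least $1/2$ inside the unit disc centered at $\la(\zeta_j)$. The Cauchy-Schwarz inequality gives $1/4\leq2\gamma\pi$, which is false for small $\gamma$.

So $\la$ maps the far part of each substrip into a substrip, and the same holds for $\mu$. Consider a limit of the maps $\la(\cdot+\xi_j)$, normalized by real translations, as $\xi_j\to-\infty$. It is a biholomorphism from $\Sigma$ onto $\Sigma'$, whose inverse is the corresponding limit of $\mu$. It maps the central line into a substrip. So it sends ends to ends, and it is affine with slope $\pm\nu$. The sign is the same for all limits, by continuity, and it is positive because $\RE\la\to-\infty$.
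\end{proof}

The next proposition rules out the behavior of the map \eqref{swap}.

\begin{prop}\label{noswap}
The number $s_*'$ is finite, and $b\to s_*'-s_*$ in substrips.
\end{prop}

\begin{proof}
Suppose first that $K'$ is not twisted. By Corollary~\ref{extreme}, $g$ is $C^1$ near $K'$. It maps $K'$ onto $K$ and intertwines the flows of $iX'$ and $iX$. So it acts on $I'$ as a translation onto $I$, and the assertion follows from \eqref{form}.

We may therefore assume that $I'$ also has positive length. We use the notation $u'=\nu u+c_0$ of Lemma~\ref{conf}.

\medskip\noindent{\bf Step 1.} \emph{There are constants $\kappa,b_0$ such that $b-\kappa u-b_0\to0$ in substrips.}
For $u_-<u<u_+$ put
$$
R(u)=\sup\{s\in I\colon|\theta(s)-u|<\pi/2\},\qquad \tilde R(u)=\max\{s\in I\colon|\theta(s)-u|\leq\pi/2\}.
$$
Both are finite. If they differ, then one of $u\pm\pi/2$ is a local extreme value of $\theta|_I$. This happens for at most countably many $u$.

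Let $\xi_j\to-\infty$, $u_j\to u$ and $b(\xi_j+iu_j)\to\beta\in[-\infty,\infty]$. If $s\in I$ is finite and $|\theta(s)-u|<\pi/2$, then the points with coordinates $(\xi_j+iu_j,s)$ are eventually in $D$, and they tend to $K$. By \eqref{form}, \eqref{angle} and Lemma~\ref{conf}, we get $s+\beta\in I'$ and $|\theta'(s+\beta)-u'|\leq\pi/2$. Together with the same argument for $g$, this gives
$$
R(u)+\beta\leq\tilde R'(u'),\qquad R'(u')-\beta\leq\tilde R(u).
$$
So $b$ is bounded in the far part of each substrip, and $b(\xi+iu)\to R'(u')-R(u)$ for $u$ outside a countable set. All limits of the translates of the harmonic function $b$ are thus one and the same function of $u$ alone. This function must be affine. We have proved the assertion, and also that
\begin{equation}\label{RR}
R'(u')=R(u)+\kappa u+b_0\quad\text{outside a countable set.}
\end{equation}
Now $R\leq s_*$, with equality on an interval, and similarly for $R'$. So if $\kappa=0$, then \eqref{RR} gives $b_0=s_*'-s_*$, and we are done. Assume from now on that $\kappa\neq0$.

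\medskip\noindent{\bf Step 2.} \emph{Near $s'=s_*'$, the boundary of $D'$ contains an almost harmonic graph.}
Let $L$ be the open interval of those $u$ for which $|u'-\theta'(s_*')|<\pi/2$. On $L$ we have $R'(u')=s_*'$. By \eqref{RR}, outside a countable subset of $L$,
$$
R(u)=\sigma_0(u):=s_*'-b_0-\kappa u .
$$
Since $\sigma_0$ is strictly monotone, it maps $L$ into the interior of $I$. The definition of $R$ and continuity then give $\theta(\sigma_0(u))=u\pm\pi/2$ on $L$, with a fixed sign. In particular, $d\theta/ds\neq0$ on $\sigma_0(L)$.

As $\rho(0,s)=0$ on $I$, the function
$$
r^{-1}\rho(re^{iu},s)=-2|\rho_z(0,s)|\cos(u-\theta(s))+O(r)
$$
is smooth up to $r=0$. For $u$ in a compact part of $L$, the implicit function theorem provides a smooth solution $s=\sigma(r,u)$ of $\rho(re^{iu},s)=0$, with $\sigma(0,u)=\sigma_0(u)$. Thus $\sigma-\sigma_0$ and its derivative with respect to $\zeta$ are $O(|z|)$.

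By \eqref{form}, $f$ extends holomorphically across these boundary points. It maps them to points of $\pd D'$ with
$$
s'=\mathcal H+(\sigma-\sigma_0),\qquad \mathcal H=\sigma_0(u)+b(\zeta).
$$
The function $\mathcal H$ is harmonic, and it tends to $s_*'$ by Step~1. By Lemma~\ref{conf} we may regard $s'$ and $\mathcal H$ as functions of $z'$ in a small sector $|\arg z'-\theta'(s_*')|<\pi/4$. In this sector $|z|\leq|z'|^{\alpha}$ for some $\alpha>0$. Let $\phi$ be the holomorphic function $\pd\mathcal H/\pd z'$. We have obtained
\begin{equation}\label{graph}
\rho'(z',s'(z'))=0,\qquad s'(z')\to s_*',\qquad \frac{\pd s'}{\pd z'}=\phi+O(|z'|^{\alpha-1}).
\end{equation}

\medskip\noindent{\bf Step 3.} \emph{The smoothness of $\pd D'$ contradicts \eqref{graph}.}
Let $\psi(s)=\rho'(0,s)$. This smooth function vanishes on an interval $[s_*'-c,s_*']$. The first relation in \eqref{graph} gives
$$
c|z'|\leq\psi(s'(z'))\leq C|z'|,
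$$
so $s'(z')>s_*'$. As we move from $z'$ to $0$ along a ray, the function $s'$ takes every value in $(s_*',s'(z')]$. Hence $0\leq\psi\leq C|z'|$ on the whole interval $[s_*'-c,s'(z')]$, whose length is bounded below.

Fix $0<\gamma<\min(\alpha,1)$. Interpolating between this bound and a bound for a high derivative of $\psi$, we get $|\psi_s(s'(z'))|\leq C|z'|^{1-\gamma}$. Consequently $|\rho'_s(z',s'(z'))|\leq C|z'|^{1-\gamma}$. Now differentiate \eqref{graph}:
$$
\rho'_{z'}+\rho'_s\,\frac{\pd s'}{\pd z'}=0 .
$$
Here $\rho'_{z'}$ has a nonzero limit as $z'\to0$. So the real function $\rho'_s$ does not vanish, and it has constant sign. It follows that the argument of $\pd s'/\pd z'$ converges, and that $|\pd s'/\pd z'|\geq c|z'|^{\gamma-1}$. Since $\gamma<\alpha$, the last relation in \eqref{graph} shows that $\phi$ has the same two properties.

Thus $\log\phi$ is holomorphic in the sector near its vertex, and its imaginary part converges there. Therefore $z'\,d\log\phi/dz'\to0$ along the central ray, and $\log|\phi|=o(\log(1/|z'|))$ on that ray. This contradicts $|\phi|\geq c|z'|^{\gamma-1}$. Hence $\kappa=0$.
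\end{proof}

We can now prove regularity at the edge $s=s_*$ of $K$, and propagate it to the rest of $K$.

\begin{lemma}\label{edge}
All derivatives of $e^\la$ and $h$ with respect to $z$ are bounded in the far part of each substrip.
\end{lemma}

\begin{proof}
Fix $k$, and let $\e$ be given by Proposition~\ref{local}. Since $K$ is twisted, there is a finite $s_1<s_*$ in $I$ such that $\theta_-<\theta(s_1)<\theta_+$ and $|\theta-\theta(s_*)|<\e/2$ on $[s_1,s_*]$. Let $\chi_1(s)$ increase from $0$ to $1$ in a very short interval $L$ around $s_1$.

By \eqref{angle}, the points of $D$ near $K$ with $s$ near $L$ have $\zeta$ in a fixed substrip. By Proposition~\ref{noswap}, their images satisfy $s'\leq s_*'-c_1$ for a constant $c_1>0$. Choose a positive integer $m_0$ with $e^{-m_0c_1}<1/8$. Next choose $\chi_0$ by Lemma~\ref{peak}, with support so close to $K$ that the preceding inequality for $s'$ applies, and that
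$$
e^{m_0(s'-s_*')}\leq2^{\e/4}
$$
on the image of a neighborhood of this support. Then $\chi=\chi_0\chi_1$ and
$$
E=2^{1+\e/2}\,(e^{-s_*'}w')^{m_0}\,e^{C_0P(z')}
$$
satisfy (a) and (b) of Proposition~\ref{local}, when $C_0$ is large.

Consider the normal segment $z=re^{i\theta(s_*)}$, $w=e^{s_*}$. As $r\to0$ we have $z'\to0$ and, by Proposition~\ref{noswap}, $s'\to s_*'$. So $|E\circ f|\geq2$ on this segment for small $r$, and there $\pd_z^jf=O(r^{-1})$ for $j\leq k$. Since $k$ is arbitrary, $e^\la$ and $h$ are $C^\infty$ up to $z=0$ along the ray $u=\theta(s_*)$.

Let $a$ be either of these two functions, and let $a_N$ be its Taylor polynomial of degree $N$ along the ray. Then $a-a_N$ is $O(|z|^N)$ on the ray, and it is bounded in the far part of each substrip. By the two constants theorem it is $O(|z|^{cN})$ in any given substrip, with $c>0$ independent of $N$. Cauchy's inequalities, with $N$ large, finish the proof.
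\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{main}}]
By Lemma~\ref{easy}, it remains to consider $f$ near an exterior contact set $K$. Suppose that $K$ is twisted, and let $L\subset(\theta_-,\theta_+)$ be a compact interval. By \eqref{angle}, the points of $D$ near $K$ with $\theta(s)$ near $L$ have $\zeta$ in a fixed substrip. By Lemma~\ref{edge} and \eqref{form}, all derivatives of $f$ are bounded at these points. So the hypothesis of Corollary~\ref{extreme} holds. It holds trivially if $K$ is not twisted.

Thus, for every $k$, the map $f$ is $C^k$ near each point of $\pd D$, and hence $f\in C^\infty(\ov D)$. By symmetry, $g\in C^\infty(\ov{D'})$. The two extensions are inverse to each other by continuity.
\end{proof}

\end{document}
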